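\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rk}[defn]{Remark}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Id}{Id}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\heat}{(\partial_t-\Delta)}
\numberwithin{equation}{section}

\begin{document}
\title[Ricci flows coming out of weakly PIC cones]{Stability and uniqueness of Ricci flows coming out of metric cones with nonnegative isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every expanding gradient Ricci soliton with nonnegative isotropic curvature is strictly linearly stable, in all dimensions $n\geq4$. This answers a question of Deruelle, Ozuch and Schulze. We deduce that a cone with nonnegative isotropic curvature over a closed simply connected manifold is smoothed out by exactly one Ricci flow with nonnegative isotropic curvature and scale invariant bounds, and that this flow is an expanding gradient soliton. We also obtain existence and uniqueness of the Ricci flow from compact spaces with isolated singularities modelled on such cones. In dimension four, the hypothesis on the cone is nonnegative Ricci curvature.
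\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
An expanding gradient Ricci soliton, or \emph{expander}, consists of a complete Riemannian manifold $(M^n,g)$ and a function $f$ with
\[
\Ric(g)+\frac g2=\nabla^2f .
\]
It generates the Ricci flow $g(t)=t\varphi_t^*g$, where $\partial_t\varphi_t=-t^{-1}\nabla f\circ\varphi_t$ and $\varphi_1=\Id$. When the curvature decays quadratically, this flow comes out of a cone. Expanders are therefore the natural candidates for continuing a Ricci flow past a conical singularity. The linear theory of such a continuation is governed by the weighted Lichnerowicz operator
\[
L_fh=\Delta_fh+2\Rm\ast h,\qquad \Delta_f=\Delta+\nabla_{\nabla f},
\]
which is symmetric on $L^2_f=L^2(e^fd\mu)$. The expander is \emph{strictly stable} if the spectrum of $L_f$ is negative.

In general the cone does not determine the flow. Angenent and Knopf \cite{AK} found cones that carry arbitrarily many expanders. Deruelle, Ozuch and Schulze \cite{DOS} showed that a positive eigenvalue of $L_f$ produces a whole family of flows from one cone. With uniqueness through isolated singularities in view, they asked whether nonnegative isotropic curvature (\emph{weakly PIC}) forces an expander to be stable, or strictly stable \cite[Question 1.1]{DOS}. This condition is preserved by the flow \cite{Ham97,BS,Ngu}. It is weaker than the conditions weakly PIC1 and weakly PIC2, and unlike them it gives no lower bound on the Ricci curvature.

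Strict stability is known for nonnegative sectional curvature \cite{DL}, for K\"ahler expanders \cite{NO,LT}, and for weakly PIC1 expanders, by recent work of Chan, Lavoyer and Lee \cite{CLL}. On the nonlinear side, Deruelle \cite{Der} proved existence and uniqueness of expanders for cones with nonnegative curvature operator, and \cite{CLL} extends this to weakly PIC2 cones. Gianniotis and Schulze \cite{GS} constructed flows from compact spaces whose conical singularities have links with curvature operator at least one. Flower, Lee and Schulze \cite{FLS} proved uniqueness from singular initial data under nonnegative sectional curvature, and under a lower PIC2 bound when the singular set is small. In dimension four, Bamler and Chen \cite{BC} construct expanders for cones of nonnegative scalar curvature by degree theory, a method that does not give uniqueness.

\subsection{Main results}
Our first result answers the question of \cite{DOS}. It makes no assumption at infinity.

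\begin{mtheorem}\label{thmA}
Let $(M^n,g,\nabla f)$, $n\geq4$, be a weakly PIC expanding gradient Ricci soliton. Then every compactly supported symmetric $2$-tensor $h$ satisfies
\[
-\langle L_fh,h\rangle_{L^2_f}\geq\lambda_n\|h\|^2_{L^2_f},\qquad
\lambda_4=\tfrac54,\quad\lambda_5=\tfrac74,\quad\lambda_n=\tfrac n2\ \text{ for }n\geq6 .
\]
In particular, the soliton is strictly stable.
\end{mtheorem}

Let $C(\gamma)$ denote the cone $((0,\infty)\times\Sigma,\ g_\gamma=dr^2+r^2\gamma)$ over a closed manifold $(\Sigma^{n-1},\gamma)$. The notion of a flow \emph{coming out of} a singular space is given in Definition \ref{def-out}. It includes the bounds $|\Rm|\leq\alpha/t$ and $\inj\geq\sqrt t/\alpha$, and it does not prescribe the manifold carrying the flow.

\begin{mtheorem}\label{thmB}
Let $n\geq4$, let $\Sigma$ be simply connected, and assume that $C(\gamma)$ is weakly PIC.
\begin{enumerate}
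\item There is a weakly PIC expanding gradient Ricci soliton on $\RR^n$ which comes out of $C(\gamma)$.
\item Every weakly PIC Ricci flow coming out of $C(\gamma)$ coincides with this soliton, up to a diffeomorphism which is the identity on the cone.
\end{enumerate}
\end{mtheorem}

Thus the non self-similar solutions of \cite{DOS} have no weakly PIC counterpart over these cones. We write $I$ for the curvature tensor of the unit sphere.

\begin{mtheorem}\label{thmC}
Let $Z$ be a compact $n$-dimensional space, $n\geq4$, with isolated conical singularities, each modelled on a cone as in Theorem \ref{thmB}. Then there is a Ricci flow on a closed manifold which comes out of $Z$ and such that
\begin{equation}\label{almost}
\Rm(g(t))+\ell(t)I\ \text{ is weakly PIC, for some function }\ell\text{ with }\lim_{t\to0}t\,\ell(t)=0 .
\end{equation}
Any two such flows agree, as long as both exist, up to a diffeomorphism which is the identity on the regular part of $Z$.
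\end{mtheorem}

No curvature condition is imposed on the regular part of $Z$. For $n=4$, a cone is weakly PIC exactly when $\Ric_\gamma\geq2\gamma$, that is, when it has nonnegative Ricci curvature. The cones in \cite{Der,CLL,GS} have $\sec_\gamma\geq1$, whereas our links may have sectional curvatures of both signs. We do not treat singular links, and the question in \cite{DOS} about unstable expanders with positive scalar curvature is not addressed here.

The main new ingredient is algebraic. The weakly PIC1 theory rests on the inequality $2\langle\Rm\ast h,h\rangle\leq R|h|^2$ of Zhao and Zhu \cite{ZZ,CLL}, which is paired with the Hardy inequality of \cite{MW}. We show that it holds for all weakly PIC curvature tensors if $n\geq6$. It fails if $n=4$ or $5$. In those dimensions we replace part of the scalar curvature $R$ by the growth rate of a concave function of the curvature, in the spirit of the three-dimensional estimate of Anderson and Chow \cite{AC}. The function is $R$ itself for $n=5$, and a power of the determinant of the Weitzenb\"ock operator on $2$-forms for $n=4$.

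\subsection{Outline of paper}
Section \ref{sec-prelim} fixes notation. Section \ref{sec-alg} proves the algebraic inequalities. Section \ref{sec-stab} turns them into a positive supersolution along any weakly PIC flow and proves Theorem \ref{thmA}. Section \ref{sec-self} shows that weakly PIC flows coming out of cones are expanders, and that these expanders form a compact family. Section \ref{sec-pert} uses the supersolution as a barrier to correct approximate solutions. In Section \ref{sec-proofs} we prove Theorem \ref{thmB} by deforming the link to the round sphere, a strategy due to Deruelle \cite{Der}, and we deduce Theorem \ref{thmC}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Isotropic curvature}
Throughout, $n\geq4$. Given an orthonormal basis, let $K=(K_{ij})$ be the matrix of sectional curvatures, with $K_{ii}=0$, and let $\rho_i=\sum_jK_{ij}=\Ric(e_i,e_i)$. If $h$ is diagonal with entries $h_i$, then $\langle\Rm\ast h,h\rangle=\sum_{i,j}K_{ij}h_ih_j$. We set
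\[
V:=\max_{|h|=1}2\langle\Rm\ast h,h\rangle .
\]

A curvature tensor is weakly PIC if its Hermitian extension is nonnegative on $(e_1+ie_2)\wedge(e_3+ie_4)$ for all orthonormal four-frames. Adding the inequalities for $e_4$ and $-e_4$ gives
\begin{equation}\label{cycle}
K_{ik}+K_{kj}+K_{jl}+K_{li}\geq0\qquad\text{for distinct }i,j,k,l .
\end{equation}
In words, $K$ has nonnegative sum along each $4$-cycle of the complete graph on $\{1,\dots,n\}$. In particular $R\geq0$.

A curvature tensor is weakly PIC1 if its product with $\RR$ is weakly PIC. In dimension three this means $\Ric\geq0$. Hence $C(\gamma)$ is weakly PIC if and only if $\Rm(\gamma)-I$ is weakly PIC1.

\begin{lemma}\label{lem-elem}
Let $\Rm$ be weakly PIC.
\begin{enumerate}
\item If $\omega_3,\dots,\omega_n\geq0$ and none of them exceeds the sum of the others, then $\sum_{a\geq3}(K_{1a}+K_{2a})\omega_a\geq0$.
\item If $n=5$, then $K_{ij}\geq-R/4$.
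\item If $n\geq5$, then $\rho_a\leq R/2$ and $|\Rm|\leq C(n)R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two of the numbers $K_{1a}+K_{2a}$ have nonnegative sum, which gives (1). For $n=5$, the six cycles through the edge $ij$ add up to $R+4K_{ij}$, which gives (2). For $n\geq5$, the sum of all cycles avoiding $a$ is a positive multiple of $R/2-\rho_a$. Finally, if $R=0$ then all cycles vanish, and the identity used for (2), applied to five-element subsets, shows that $K=0$ in every basis. The last claim follows by compactness.
\end{proof}

In Uhlenbeck frames, the curvature of a Ricci flow satisfies $\heat\Rm=2Q(\Rm)$, and
\begin{equation}\label{shift}
Q(\Rm+aI)=Q(\Rm)+2a\Ric\wedge\mathrm{id}+(n-1)a^2I .
\end{equation}
Here $\Ric\wedge\mathrm{id}$ has eigenvalue $(\rho_i+\rho_j)/2$ on $e_i\wedge e_j$ in an eigenbasis of $\Ric$. If $S$ is weakly PIC and vanishes on an isotropic plane, then $Q(S)\geq0$ on that plane \cite{Ham97,BS,Ngu}.

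\subsection{Soliton identities}
We normalize the potential of an expander by $|\nabla f|^2+R=f-n/2$. Then $\Delta f=R+n/2$, $\Delta_ff=f$ and $L_f\Ric=-\Ric$. If $R\geq0$, then $f\geq n/2$, and for $a>0$,
\begin{equation}\label{basic}
-\Delta_fe^{-f}=\Big(R+\frac n2\Big)e^{-f},\qquad
-\Delta_ff^{-a}\geq\Big(a-\frac{a(a+1)}f\Big)f^{-a}.
\end{equation}
A function $F$ on $M$ is extended to space-time as $F\circ\varphi_t$ and keeps its name. Then $\heat F=-t^{-1}(\Delta_fF)\circ\varphi_t$.

\subsection{Ricci flows coming out of conical spaces}
We identify a singular space with its regular part. A \emph{conical space} $(Z,g_Z)$ is either a cone $C(\gamma)$ or a compact space with isolated conical singularities. The latter is a connected Riemannian manifold which, outside a compact set, is a finite union of ends $(0,1]\times\Sigma$. On each end we require $|\nabla^k(g_Z-g_\gamma)|=o(r^{-k})$ as $r\to0$, for some metric $\gamma$ on $\Sigma$ and all $k\geq0$. We extend $r$ smoothly by a function which is at least $1$ off the ends.

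\begin{defn}\label{def-out}
A complete connected Ricci flow $(M,g(t))_{t\in(0,T]}$, $T\leq\infty$, \emph{comes out of} $Z$ if $Z$ is embedded in $M$ as an open subset and the following holds for some $\alpha>0$, where $r:=0$ on $M\setminus Z$.
\begin{enumerate}
\item $g(t)\to g_Z$ in $C^\infty_{loc}(Z)$ as $t\to0$.
\item $|\Rm(g(t))|\leq\alpha/t$ and $\inj(g(t))\geq\sqrt t/\alpha$.
\item For all $a>0$ (all $a<1$ if $Z$ is not a cone), the set $\{r\leq a\}$ is compact and has one component for each singular point. Each component has $g(t)$-diameter at most $\alpha(a+\sqrt t)$.
\end{enumerate}
Two such flows are \emph{equivalent} if they are related by a time-independent diffeomorphism which is the identity on $Z$.
\end{defn}

Apply pseudolocality \cite{Per,CTY,Lu} and Shi's estimates \cite{Shi} at initial times tending to $0$, and integrate the flow equation. This gives constants $\Lambda$ and $C_k$ such that
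\begin{equation}\label{outer}
|\nabla^k(g(t)-g_Z)|_{g_Z}\leq C_k\,t\,r^{-2-k}\qquad\text{on }\{r\geq\Lambda\sqrt t\}.
\end{equation}
These constants depend only on $Z$, and they are uniform for cones whose links lie in a $C^\infty$-compact family. We take $\Lambda$ so large that $g(t)$ and $g_Z$ are comparable on this region. We fix a cutoff function $\chi$ which is $0$ on $(-\infty,\Lambda]$ and $1$ on $[2\Lambda,\infty)$, and we put
\[
\psi:=\frac{\sqrt t}{r+\sqrt t}.
\]

An \emph{expander coming out of} $C(\gamma)$ is an expander whose flow comes out of $C(\gamma)$, with $\nabla f=\frac12r\partial_r$ on the cone. For such an expander, $f$ is comparable to $1+r^2$ and $|\Rm|\leq C/f$.

\section{The curvature term of the Lichnerowicz operator}\label{sec-alg}

In dimension four, let $A$ and $C$ be the diagonal blocks of $\Rm$ with respect to $\Lambda^2=\Lambda^+\oplus\Lambda^-$, and let $B$ be the off-diagonal block. Put
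\[
s=\tr A=\tr C=R/4,\qquad P_+=s\Id-A,\qquad P_-=s\Id-C .
\]
Then $\Rm$ is weakly PIC if and only if $P_\pm\geq0$ \cite{Ham97}. When $P_\pm>0$, set
\[
F_+:=\tr\Big[P_+^{-1}\big((|A|^2+|B|^2)\Id-A^2-BB^T\big)\Big],
\]
and define $F_-$ in the same way from $P_-$, $C$ and $B^T$.

\begin{prop}\label{prop-alg}
Let $\Rm$ be weakly PIC.
\begin{enumerate}
\item If $n\geq6$, then $V\leq R$.
\item If $n=5$ and $R>0$, then $V\leq\frac12R+|\Ric|^2/R$.
\item If $n=4$ and $P_\pm>0$, then $V\leq\frac12R+\frac14(F_++F_-)$.
\end{enumerate}
\end{prop}

\begin{rk}
The three cases are needed. The conformally flat tensor with $K_{ij}=1$ for $i<j<n$ and $K_{in}=-1$ is weakly PIC, and it violates $V\leq R$ for $n=4,5$. For $n=4$, the one with $K_{ij}=2$ and $K_{i4}=-1$ has $V=4+2\sqrt7$, while $\frac12R+|\Ric|^2/R=9$.
\end{rk}

\subsection{Dimension at least six}
Let $h$ be diagonal and put $m=n-2\geq4$. Consider a cycle as in \eqref{cycle}, with sum $c\geq0$, and let $O$ be the set of indices it omits. Give it the weight
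\[
q=(h_i+h_j-h_k-h_l)^2+\beta_1\sum_{a\in O}h_a^2+\beta_2\Big(\sum_{a\in O}h_a\Big)^2,
\]
where
\[
\beta_1=\frac{m(m-3)^2-4}{(m-1)(m-2)(m-3)}\geq0,\qquad\beta_2=\frac2{(m-2)(m-3)} .
\]
The cycles through the edge $12$ are $1\to2\to a\to b\to1$, for ordered pairs $a\neq b$ in $\{3,\dots,n\}$. Let $P=\sum_{a\geq3}h_a^2$ and $T=\sum_{a\geq3}h_a$. Summed over these cycles, the three squares or sums of squares in $q$ give respectively
\begin{gather*}
m(m-1)(h_1-h_2)^2+2mP-2T^2,\qquad(m-1)(m-2)P,\\
2(m-2)P+(m-2)(m-3)T^2 .
\end{gather*}
The total weight of the edge is therefore $m(m-1)\big((h_1-h_2)^2+P\big)=m(m-1)(|h|^2-2h_1h_2)$. Hence
\[
\frac R2|h|^2-\langle\Rm\ast h,h\rangle=\sum_{i<j}K_{ij}\big(|h|^2-2h_ih_j\big)=\frac1{m(m-1)}\sum_{\text{cycles}}q\,c\geq0 .
\]
This proves (1).\qed

\subsection{Dimension five}
Normalize $R=2$, so that $\sum\rho_i=2$. Since $|\rho|\leq|\Ric|$, it suffices to show that, in any basis, the largest eigenvalue $\mu$ of $K$ is at most $\frac12+\frac14|\rho|^2$. Suppose instead that
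\begin{equation}\label{contra}
\mu>\tfrac12+\tfrac14|\rho|^2,\qquad\text{and hence}\qquad\mu>|\rho|/\sqrt2 .
\end{equation}
Let $Kh=\mu h$ with $h\neq0$ and $h_1\geq\dots\geq h_5$. Put $\delta_i=h_i-h_{i+1}$ and $\tau=\sum h_i$. After changing the sign of $h$ and reordering, we may assume $h_1+h_2>0$.

\smallskip
\noindent\emph{Step 1: consequences of the eigenvalue equation.}
Summing all the rows gives $\mu\tau=\rho\cdot h$, so
\begin{equation}\label{tau}
\tau^2<2|h|^2 .
\end{equation}
With $\omega_a=\frac12(h_1+h_2)-h_a\geq0$, the sum of the first two rows reads
\[
(h_1+h_2)\Big(\mu-\frac{\rho_1+\rho_2}2\Big)=-\sum_{a\geq3}(K_{1a}+K_{2a})\omega_a .
\]
The left side is positive by \eqref{contra}, so Lemma \ref{lem-elem}(1) forces $\omega_5>\omega_3+\omega_4$. The same argument applies to $-h$ when $h_4+h_5<0$. Thus
\begin{equation}\label{gaps}
\delta_4>\delta_2+\tfrac12\delta_1,\qquad\text{and}\qquad\delta_1>\delta_3+\tfrac12\delta_4\ \text{ if }h_4+h_5<0 .
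\end{equation}

\smallskip
\noindent\emph{Step 2: averaging the middle entries.}
Let $m=\frac13(h_2+h_3+h_4)$, $X=h_1-m$ and $Y=m-h_5$. Put
\[
k=(h_1,m,m,m,h_5),\qquad\eta=h-k,\qquad N=|k|^2=k\cdot h .
\]
Note that $\eta_2=\frac13(2\delta_2+\delta_3)$, $-\eta_4=\frac13(\delta_2+2\delta_3)$, $X=\delta_1+\eta_2$ and $Y=\delta_4-\eta_4$. In particular $\eta_2\leq Y$, by \eqref{gaps}. We claim that the conditions
\begin{equation}\label{two}
-\eta_4\leq X\qquad\text{and}\qquad|\eta|^2\leq N/2
\end{equation}
cannot both hold.

For an arrangement $(a,b,c)$ of $\{2,3,4\}$, let $C_{ab}=K_{15}+K_{5a}+K_{ab}+K_{b1}\geq0$. Then $\sum C_{ab}=2+4K_{15}$, and for fixed $a$,
\[
\sum_bC_{ba}=K_{15}+K_{1a}-2K_{5a}+\rho_5+\rho_a,\qquad
\sum_bC_{ab}=K_{15}+K_{5a}-2K_{1a}+\rho_1+\rho_a .
\]
Solve these equations for $K_{1a}$ and $K_{5a}$. Since $\sum\eta_a=0$, we get
\[
\sum_aK_{1a}\eta_a=\rho\cdot\eta-\frac13\sum C_{ab}(\eta_a-\eta_c),\qquad
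\sum_aK_{5a}\eta_a=\rho\cdot\eta-\frac13\sum C_{ab}(\eta_b-\eta_c).
\]
Insert this in $\mu N=k\cdot Kh=m\,\rho\cdot h+X(Kh)_1-Y(Kh)_5$. With $D=X-Y$, $\kappa=m+D$ and $v=2m(Xe_1-Ye_5)+\kappa\eta$, the result is
\begin{equation}\label{ident5}
\mu N=2m^2+XY+v\cdot\rho-\sum\theta_{ab}C_{ab},\qquad
\theta_{ab}=\frac{XY}2+\frac X3(\eta_a-\eta_c)-\frac Y3(\eta_b-\eta_c).
\end{equation}

The sum of the $C_{ab}$ over the even arrangements equals the sum over the odd ones. So $\sum\theta_{ab}C_{ab}\geq0$ as soon as each even coefficient and each odd coefficient have nonnegative sum. An even and an odd arrangement differ by a transposition, and the possible sums are
\[
XY-(X-Y)\eta_c,\qquad Y(X-\eta_b),\qquad X(Y+\eta_a).
\]
The last two are nonnegative. The first is nonnegative when $-X\leq\eta_c\leq Y$, which holds under \eqref{two}.

Let $v_0$ be the component of $v$ orthogonal to $(1,\dots,1)$. Then
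\[
|v_0|^2=4m^2\big(X^2+Y^2-\tfrac15D^2\big)+\kappa^2|\eta|^2,\qquad
v\cdot\rho-\frac N4|\rho|^2\leq\frac{|v_0|^2}N+\frac{4mD}5-\frac N5,
\]
where the inequality uses $\sum\rho_i=2$. Since $N=5m^2+2mD+X^2+Y^2$ and $\tau=5m+D$, under \eqref{two} the identity \eqref{ident5} yields
\begin{align*}
N\Big(\frac12+\frac{|\rho|^2}4-\mu\Big)&\geq\frac{7N}{10}-2m^2-XY-\frac{4mD}5-\frac{|v_0|^2}N\\
&=\frac{(N-2m\tau)^2}{5N}+\kappa^2\Big(\frac12-\frac{|\eta|^2}N\Big)\geq0 .
\end{align*}
This contradicts \eqref{contra} and proves the claim.

\smallskip
\noindent\emph{Step 3: the case $h_4+h_5<0$.}
By \eqref{gaps}, $-\eta_4\leq X$ and $h_1-h_5\geq3(h_2-h_4)$. Hence $N\geq\frac92(h_2-h_4)^2$, while $|\eta|^2\leq\frac23(h_2-h_4)^2$. So \eqref{two} holds, which is impossible.

\smallskip
\noindent\emph{Step 4: the case $h_4+h_5\geq0$.}
Now $h_4\geq0$, so
\[
2|\eta|^2-N=h_2^2+h_3^2+h_4^2-2(h_2h_3+h_2h_4+h_3h_4)-h_1^2-h_5^2\leq0 .
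\]
By Step 2, $-\eta_4>X$. This means $\delta_3>3\delta_1+\delta_2$, and so $\delta_3\geq h_1-h_3$. Put $d=h_4$, $w=h_4+h_5\in[0,2d]$ and $P=\sum_{j\leq3}(h_j-d)\geq3\delta_3$. Then
\[
h_1^2+h_2^2+h_3^2\leq\tfrac13(3d+P)^2+\tfrac2{27}P^2,\qquad\tau=3d+P+w .
\]
Inserting this in \eqref{tau} gives $2dP+10dw-w^2<d^2$. Therefore $d>0$ and $2P+8w<d$.

Let $x=-\rho_5$. By the fifth row of $Kh=\mu h$ and Lemma \ref{lem-elem}(2),
\[
\mu(d-w)=dx-\sum_{j\leq3}K_{5j}(h_j-d)\leq dx+\frac P2\leq dx+\frac d4-2w .
\]
So $\mu\leq x+\frac14+(\mu-2)w/d$, with $0\leq w/d<\frac18$. It follows that $\mu\leq\max\{x+\frac14,\frac87x\}$. On the other hand $|\rho|^2\geq x^2+\frac14(2+x)^2$, so \eqref{contra} gives $\mu>\frac34+\frac14x+\frac5{16}x^2$. This quadratic exceeds both $x+\frac14$ and $\frac87x$ for all real $x$. The contradiction proves (2).\qed

\subsection{Dimension four}
Let $h$ be diagonal with $|h|=1$. The function $F_+$ is a sum of terms $\langle P_+^{-1}y,y\rangle$ with $y$ linear in $\Rm$: take for $y$ the cross products of the columns of $A$ and $B$ with the basis vectors. The same holds for $F_-$. So $F_++F_-$ is convex, and it is $O(4)$-invariant. Averaging $\Rm$ over the group generated by the reflections $e_i\mapsto-e_i$ preserves $R$ and $\langle\Rm\ast h,h\rangle$, and does not increase $F_++F_-$. We may thus assume that $A=C=\operatorname{diag}(a_i)$ and $B=\operatorname{diag}(b_i)$, where
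\[
a_1\pm b_1=K_{12},K_{34},\qquad a_2\pm b_2=K_{13},K_{24},\qquad a_3\pm b_3=K_{14},K_{23}.
\]

Below $\{i,j,k\}=\{1,2,3\}$ and $p_i=a_j+a_k>0$. Define
\begin{align*}
2H_0&=h_1+h_2+h_3+h_4,&2H_1&=h_1+h_2-h_3-h_4,\\
2H_2&=h_1-h_2+h_3-h_4,&2H_3&=h_1-h_2-h_3+h_4,
\end{align*}
and $Y_i=H_0H_i-H_jH_k$. Then $H_0^2+\dots+H_3^2=1$, and
\begin{align*}
\langle\Rm\ast h,h\rangle&=s-2\sum_ip_iH_i^2+2\sum_ib_iY_i,\\
\frac{F_++F_-}8&=\sum_i\Big(\frac{p_i}8+\frac{(p_j-p_k)^2}{8p_i}+\frac{b_j^2+b_k^2}{4p_i}\Big).
\end{align*}
We apply the elementary inequalities
\[
\frac{b_j^2}{4p_i}\geq b_jY_j-p_iY_j^2,\qquad
\frac{(p_j-p_k)^2}{8p_i}\geq\frac12(p_j-p_k)(H_k^2-H_j^2)-\frac{p_i}2(H_k^2-H_j^2)^2 .
\]
Collecting the coefficient of each $p_i$, we obtain
\[
s+\frac{F_++F_-}8-\langle\Rm\ast h,h\rangle\geq\sum_ip_iD_i,
\]
where, with $u=H_j^2+H_k^2$,
\[
D_i=\frac18+\frac u2+H_i^2-\frac12(H_j^2-H_k^2)^2-Y_j^2-Y_k^2 .
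\]
Since $Y_j^2+Y_k^2=u(1-u)-4H_0H_1H_2H_3$ and $u=1-H_0^2-H_i^2$, this equals
\[
D_i=\frac12\Big(H_0^2-H_i^2-\frac12\Big)^2+2\big(H_0H_i+H_jH_k\big)^2\geq0 .
\]
This proves (3).\qed

\section{Strict stability}\label{sec-stab}

\subsection{A supersolution along weakly PIC flows}
Given a positive function $\upsilon$, we define an exponent $\theta$ and a function $\phi$ by
\[
(\theta,\phi)=\begin{cases}
\big(\frac34,\ [\det(P_++2\upsilon)\det(P_-+2\upsilon)]^{1/6}\big)&\text{if }n=4,\\
\big(\frac12,\ R+\upsilon\big)&\text{if }n=5,\\
(0,\ R+\upsilon)&\text{if }n\geq6 .
\end{cases}
\]
Then $\upsilon\leq\phi\leq C(R+\upsilon)$, and $\lambda_n=\theta+(1-\theta)\frac n2$.

\begin{lemma}\label{lem-super}
Let $g(t)$, $t>0$, be a weakly PIC Ricci flow, and let $U>0$ solve $\heat U=RU$. For $\varepsilon>0$, take $\upsilon=\varepsilon t^{n/2-1}U$. Then $\Phi:=(t\phi)^\theta(t^{n/2}U)^{1-\theta}$ satisfies
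\[
(\partial_t-\Delta-V)\Phi\geq\frac{\lambda_n-C(n)\,\varepsilon\,t^{n/2}U}{t}\,\Phi .
\]
\end{lemma}
\begin{proof}
Since $(x,y)\mapsto x^\theta y^{1-\theta}$ is concave, it suffices to show that
\begin{equation}\label{rates}
\theta\,\frac{\heat\phi}{\phi}+(1-\theta)R\geq V-C\upsilon .
\end{equation}
For $n\geq6$, this is Proposition \ref{prop-alg}(1). In the other cases we use $\heat\upsilon\geq R\upsilon$.

For $n=5$ we have $\heat\phi\geq2|\Ric|^2$. Where $R>0$, Lemma \ref{lem-elem}(3) gives $|\Ric|^2/(R+\upsilon)\geq|\Ric|^2/R-C\upsilon$, and Proposition \ref{prop-alg}(2) applies. Where $R=0$ we have $V=0$.

For $n=4$, regard $P_\pm[\,\cdot\,]$ as linear maps on curvature tensors. Then $\phi=\phi_0(S)$, where $S=\Rm+\upsilon I$ and $\phi_0=(\det P_+\det P_-)^{1/6}$ is concave. The $\Lambda^+$-block of $Q$ is $A^2+BB^T+2A^\#$, with $A^\#$ the adjugate of $A$ \cite{Ham97}. In an eigenbasis of $A$ one finds
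\[
P_+[Q]=(|A|^2+|B|^2)\Id-A^2-BB^T+2AP_+,
\]
and likewise for $P_-$. Therefore $D\phi_0(2Q)/\phi_0=\frac13(R+F_++F_-)$. Proposition \ref{prop-alg}(3), applied to $S$, now reads
\[
V(S)\leq\frac34\,\frac{D\phi_0(2Q(S))}{\phi_0(S)}+\frac14R(S).
\]
By \eqref{shift}, $P_\pm[Q(S)]=P_\pm[Q(\Rm)]+(R\upsilon+6\upsilon^2)\Id$. Hence
\[
\heat P_\pm[S]\geq2P_\pm[Q(S)]-12\upsilon^2\Id .
\]
As $P_\pm[S]\geq2\upsilon$, concavity gives $\heat\phi\geq D\phi_0(2Q(S))-6\upsilon\phi$. Finally, $V(S)$ and $R(S)$ differ from $V$ and $R$ by $O(\upsilon)$, and \eqref{rates} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
By \eqref{basic}, the function $U=t^{-n/2}e^{-f}$ solves $\heat U=RU$ along the self-similar flow, and $t^{n/2}U\leq1$. The corresponding function $\Phi$ is scale invariant. So at time $1$, Lemma \ref{lem-super} reads
\begin{equation}\label{ell-super}
-\Delta_f\Phi-V\Phi\geq(\lambda_n-C\varepsilon)\Phi,\qquad\Phi>0 .
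\end{equation}
Multiply by $|h|^2e^f/\Phi$ and integrate by parts. Using Kato's inequality, we get
\[
(\lambda_n-C\varepsilon)\int|h|^2e^f\leq\int\big(|\nabla|h||^2-V|h|^2\big)e^f\leq-\langle L_fh,h\rangle_{L^2_f}.
\]
Letting $\varepsilon\to0$ proves the theorem.\qed

\section{Self-similarity and compactness of the solutions}\label{sec-self}

\subsection{Self-similarity}
The tensor $w$ used below comes from \cite{DSS,CLP}, where weakly PIC1 flows are treated.

\begin{prop}\label{prop-self}
A weakly PIC Ricci flow coming out of a cone $C(\gamma)$ is the flow of an expander coming out of $C(\gamma)$.
\end{prop}
\begin{proof}
\emph{Step 1: the potential.}
Let $u_0=\frac14\chi(r/\sqrt t)r^2$. By \eqref{outer}, $|\nabla^k\heat u_0|\leq C_k(r+\sqrt t)^{-k}$. Solve $\heat v=-\heat u_0$ with zero data at a time $t_0$, and let $t_0\to0$. We obtain a solution $u=u_0+v$ of the heat equation with $|v|\leq Ct$. Use interior estimates at scale $\sqrt t$, and estimates up to $t=0$ at scale $r$ where $r\gg\sqrt t$. They give $|\nabla^kv|\leq C_kt(r+\sqrt t)^{-k}$. Consequently $|\nabla^2u|\leq C$, and
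\[
w:=\nabla^2u-\frac g2-t\Ric\qquad\text{satisfies}\qquad|w|\leq C\psi^2 .
\]
Both $\nabla^2u$ and $\frac g2+t\Ric$ solve the Lichnerowicz heat equation. So $\heat|w|\leq V|w|$ wherever $w\neq0$.

\smallskip
\noindent\emph{Step 2: a barrier.}
Choose $C_1$ such that $q=u+C_1t$ is comparable to $r^2+t$. Then $|\nabla q|^2\leq Cq$ and $V\leq C/q$. The function $\psi_1=(t/q)^{1/2}$ is comparable to $\psi$ and satisfies
\[
(\partial_t-\Delta-V)\psi_1\geq\Big(\frac1{2t}-\frac Cq\Big)\psi_1 .
\]
The bracket is at least $\frac1{4t}$ outside $\{q\leq Lt\}$, for a large constant $L$.

Fix $t_0>0$. Let $U$ solve $\heat U=RU$ for $t\geq t_0$, starting from a nonnegative function of integral one which is supported in $\{q\leq Lt_0\}$ and bounded by $Ct_0^{-n/2}$. The constants below do not depend on $t_0$. The integral of $U$ is conserved, and the flow has bounded geometry at scale $\sqrt t$. Hence $U\leq Ct^{-n/2}$. Moreover
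\[
\frac d{dt}\int qU\,d\mu=\int(\partial_tq+\Delta q)U\,d\mu\leq C .
\]
So half of the mass of $U$ lies in a set $\{q\leq Ct\}$. By Definition \ref{def-out}(3), this set has diameter at most $C\sqrt t$. The parabolic Harnack inequality then gives $U\geq ct^{-n/2}$ on $\{q\leq Lt\}$ for $t\geq2t_0$.

Let $\Phi$ be given by Lemma \ref{lem-super}, with $\varepsilon$ so small that $(\partial_t-\Delta-V)\Phi\geq\Phi/t$. For $t\geq2t_0$ we have $\Phi\leq C$ everywhere and $\Phi\geq c$ on $\{q\leq Lt\}$. So for a large constant $b$, the bounded function $\Psi=\psi_1+b\Phi$ satisfies
\[
(\partial_t-\Delta-V)\Psi\geq\frac\Psi{4t}.
\]

\smallskip
\noindent\emph{Step 3: conclusion.}
The quotient $|w|/\Psi$ is at most $C\psi$, so it tends to zero at spatial infinity. The maximum principle on $[2t_0,t]$ gives $|w|\leq C(t_0/t)^{1/4}$. Letting $t_0\to0$, we find $w=0$, which is the soliton equation.

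Its trace and divergence give $\Delta u=\frac n2+tR$ and $2\Ric(\nabla u)=-t\nabla R$. Hence $\partial_t\nabla u=2\Ric(\nabla u)+\nabla\Delta u=0$. The vector field $\nabla u$ therefore equals its initial value $\frac12r\partial_r$ on the cone, and it generates the flow.
\end{proof}

\subsection{Compactness}
The next lemma is a variant of a known computation for ancient solutions, compare \cite{CL}.

\begin{lemma}\label{lem-ric}
On a weakly PIC expander coming out of a cone, the sum of the two smallest eigenvalues of $\Ric$ is at least $-1$. Moreover $|\Rm|\leq C(n)(R+1)$.
\end{lemma}
\begin{proof}
Let $\rho_1\leq\dots\leq\rho_n$ be the eigenvalues. The function $H=\rho_1+\rho_2$ tends to $0$ at infinity. Suppose it has a negative minimum. At that point put $\kappa_a=K_{1a}+K_{2a}$ and $\omega_a=\rho_a-H/2\geq0$. The identity $L_f\Ric=-\Ric$ gives
\[
0\leq-H-H^2-2\sum_{a\geq3}\kappa_a\omega_a .
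\]
The last sum is nonnegative. For $n\geq5$ this follows from Lemma \ref{lem-elem}(1), because $2\rho_n\leq R$ and $H<0$ imply $\omega_n\leq\omega_3+\dots+\omega_{n-1}$. For $n=4$ it follows from $\kappa_3+\kappa_4\geq0$ and $\kappa_4-\kappa_3=\omega_4-\omega_3\geq0$. Hence $H\geq-1$.

For $n\geq5$ the curvature bound is Lemma \ref{lem-elem}(3). For $n=4$, the conditions $P_\pm\geq0$ bound $A$ and $C$ in terms of $R$, and $H\geq-1$ bounds $\Ric$ in terms of $R+1$.
\end{proof}

\begin{prop}\label{prop-comp}
Let $\gamma_j\to\gamma$ smoothly, and let $(M_j,g_j)$ be weakly PIC expanders coming out of $C(\gamma_j)$. After passing to a subsequence, there are a weakly PIC expander $(M,g)$ coming out of $C(\gamma)$ and diffeomorphisms $\Theta_j:M\to M_j$, equal to the identity on $\{r\geq2\Lambda\}$, such that $\Theta_j^*g_j\to g$ in $C^\infty_{loc}$.
\end{prop}
\begin{proof}
The region $\{r\geq\Lambda\}$ is controlled by \eqref{outer}. We bound the potential on the rest as in \cite{BC}. On $\{r=\Lambda\}$ we have $f_j=|\nabla f_j|^2+R+\frac n2\leq C$. Since $\Delta f_j\geq\frac n2$, the same bound holds on the compact set $\{r\leq\Lambda\}$. So $R\leq C$ there, and $|\Rm|\leq C$ everywhere by Lemma \ref{lem-ric}.

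Suppose that a ball $B(x,d)$ with $d\geq2$ lies in $\{r\leq\Lambda\}$. For a large constant $C'$, the function $f_j-C'd^{-1}\sqrt{1+d(x,\cdot)^2}$ attains its maximum over the closed ball in the interior. Laplacian comparison gives $\frac n2\leq C/d$ at that point. So the sets $\{r\leq\Lambda\}$ have bounded diameter. They are noncollapsed near their boundary, and hence the injectivity radii are bounded from below.

Shi's estimates and the soliton equation bound all derivatives of $\Rm$ and $f_j$. The Cheeger--Gromov theorem now gives a limit expander, and the diffeomorphisms can be chosen to be the identity on $\{r\geq2\Lambda\}$. The limit satisfies \eqref{outer} and $\nabla f=\frac12r\partial_r$ on $\{r\geq\Lambda\}$. Extending the embedding of the cone by the flow of $\nabla f$, we see that it comes out of $C(\gamma)$.
\end{proof}

\section{Correcting approximate solutions}\label{sec-pert}

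\subsection{Set-up of the equation}
Let $g_0(t)$ be the flow of a weakly PIC expander coming out of $C(\gamma)$. We treat two situations at once.

\smallskip
\noindent(I) Here $Z=C(\gamma')$, where $\gamma'$ is close to $\gamma$ and lies in a fixed $C^\infty$-compact family. We take $T=\infty$, we let $M$ be the manifold carrying $g_0$, and we set
\begin{equation}\label{gbar}
\bar g(t)=g_0(t)+\chi(r/\sqrt t)\,(g_Z-g_\gamma).
\end{equation}

\noindent(II) Here $Z$ is a compact space with isolated conical singularities, and an expander $g_0$ is given for each singular point. The time $T$ is small. We form the closed manifold $M$ by gluing the region $\{r\leq1\}$ of each expander to $Z$ along $(0,1]\times\Sigma$. We define $\bar g$ by \eqref{gbar} on $\{r\leq\frac12\}$ and by $g_Z+\hat\chi(r)(g_0(t)-g_\gamma)$ elsewhere, where $\hat\chi$ is $1$ for $r\leq\frac12$ and $0$ for $r\geq\frac34$.

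\smallskip
In both cases $\bar g$ has bounded geometry at scale $\sqrt t$ and satisfies \eqref{outer} for $r\geq2\Lambda\sqrt t$. The constants do not depend on $\gamma'$ or $T$. Put
\[
E=\partial_t\bar g+2\Ric(\bar g),\qquad\|k\|=\sum_{j\leq3}t^{j/2}|\bar\nabla^jk| .
\]
For each fixed $L$, both $\|\bar g-g_0\|$ and $t\|E\|$ tend to zero uniformly on $\{r\leq L\sqrt t\}$, as $\gamma'\to\gamma$ in case (I) and as $T\to0$ in case (II). On $\{r\geq L\sqrt t\}$ we have $t\|E\|\leq Ct/r^2\leq C\psi/L$. Let $L_2$ be the constant fixed in the proof of Lemma \ref{lem-barrier}. It follows that
\[
\epsilon:=\sup_{M\times(0,T]}\frac{t\|E\|}\psi+\sup_{\{r\leq L_2\sqrt t\}}\|\bar g-g_0\|
\]
tends to $0$ in these limits.

For $\hat g=\bar g+h$, let $W^k=\hat g^{ij}(\hat\Gamma-\bar\Gamma)^k_{ij}$. The Ricci--DeTurck flow $\partial_t\hat g=-2\Ric(\hat g)+\mathcal L_W\hat g$ takes the form
\begin{equation}\label{rdt}
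\partial_th=\hat g^{ij}\nabla_i\nabla_jh+2\Rm\ast h-\Ric\circ h-h\circ\Ric-E+O\big(|\Rm||h|^2+|\nabla h|^2\big),
\end{equation}
where the connection and curvature are those of $\bar g$. We use the standard theory of this equation on backgrounds of bounded geometry \cite{Shi,Sim}. A solution exists as long as $|h|$ stays small, and it satisfies local derivative estimates, which hold up to the initial time where the data are smooth.

\subsection{Pointwise estimates}

\begin{lemma}\label{lem-barrier}
If $\epsilon$ is small, there is a function $\Psi$, comparable to $\psi$, which is locally the minimum of at most two smooth functions. Where one of these realizes the minimum, it satisfies, with respect to $\bar g$,
\[
(\partial_t-\Delta-V)\Psi\geq\frac\Psi{10t},\qquad\sqrt t\,|\nabla\Psi|+t|\nabla^2\Psi|\leq C\Psi .
\]
\end{lemma}
\begin{proof}
On the expander, $V\leq C/f$. Let $\Phi$ be as in \eqref{ell-super}, with $\lambda_n-C\varepsilon\geq1$. By \eqref{basic}, for $b$ large the function $\Psi_1=f^{-1/4}+b\Phi$ satisfies $-\Delta_f\Psi_1-V\Psi_1\geq\frac18\Psi_1$. Its self-similar extension therefore has the required properties on $\{r\leq L_2\sqrt t\}$ when $\epsilon$ is small.

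The function $\Psi_2=b'\sqrt t/r$ satisfies $(\partial_t-\Delta-V)\Psi_2\geq(\frac1{2t}-\frac C{r^2})\Psi_2$ for $r\geq2\Lambda\sqrt t$. So it has the required properties on $\{r\geq L_1\sqrt t\}$, for a fixed large $L_1$.

Choose $b'$ so that $\Psi_2>\Psi_1$ on $\{r\leq L_1\sqrt t\}$. Since $\Psi_1$ decays no faster than $(\sqrt t/r)^{1/2}$, there is $L_2>L_1$ with $\Psi_2<\Psi_1$ on $\{r=L_2\sqrt t\}$. Take $\Psi=\min\{\Psi_1,\Psi_2\}$ on $\{r\leq L_2\sqrt t\}$ and $\Psi=\Psi_2$ elsewhere.
\end{proof}

\begin{lemma}\label{lem-contr}
There are $\delta,c>0$ with the following property. Let $\epsilon\leq\delta$, and let $h(t_0)$ be smooth with bounded derivatives and $\delta':=\sup\|h(t_0)\|/\psi\leq\delta$. Then the solution of \eqref{rdt} exists on $[t_0,T]$ and
\[
|h|/\psi+\sqrt t\,|\nabla h|+t|\nabla^2h|\leq C(\epsilon+\delta').
\]
Two such solutions, started at times not later than $t_0$, satisfy $|h_1-h_2|\leq C(t_0/t)^c\psi$ for $t\geq t_0$.
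\end{lemma}
\begin{proof}
Suppose that the solutions under consideration satisfy $|h|+\sqrt t|\nabla h|+t|\nabla^2h|\leq\delta_0$. Let $k$ be either $h_1$ or $h_1-h_2$. By \eqref{rdt},
\[
\big|\partial_tk-\hat g_1^{ij}\nabla_i\nabla_jk-2\Rm\ast k+\Ric\circ k+k\circ\Ric\big|\leq C\delta_0\Big(\frac{|k|}t+\frac{|\nabla k|}{\sqrt t}\Big)+\frac{\epsilon\psi}t,
\]
and the last term is absent when $k=h_1-h_2$.

Let $\hat k=k/\Psi$, where $\Psi$ denotes a smooth function realizing the minimum at the point considered. In the evolution of $|\hat k|^2$, the Ricci terms cancel against the time derivative of the metric, up to $O(\epsilon|\hat k|^2/t)$. For $\delta_0$ and $\epsilon$ small, Lemma \ref{lem-barrier} and Young's inequality give
\[
\big(\partial_t-\hat g_1^{ij}\nabla_i\nabla_j-2\hat g_1^{ij}\nabla_i\log\Psi\,\nabla_j\big)|\hat k|^2\leq-\frac{|\hat k|^2}{20t}+\frac{C\epsilon^2}t .
\]
The function $|\hat k|^2$ built from this smooth branch touches the true one from below. Also, $|\hat k|$ grows at most linearly. So the maximum principle applies, and it gives
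\[
\sup|\hat k|(t)\leq(t_0/t)^{1/40}\sup|\hat k|(t_0)+C\epsilon,
\]
with no $\epsilon$-term for differences.

For $k=h_1$ this gives $|h_1|\leq C(\epsilon+\delta')\psi$. Schauder estimates at scale $\sqrt t$ then bound $\sqrt t|\nabla h_1|+t|\nabla^2h_1|$ by $C(\epsilon+\delta')$. For $\delta$ small this improves the assumed bound $\delta_0$, so the estimates hold on all of $[t_0,T]$.
\end{proof}

\subsection{Existence and local uniqueness}

\begin{prop}\label{prop-pert}
Let $\epsilon\leq\delta$.
\begin{enumerate}
\item There is a solution $\hat g=\bar g+h$ of \eqref{rdt} on $M\times(0,T]$ with $|h|/\psi+\sqrt t|\nabla h|+t|\nabla^2h|\leq C\epsilon$. It satisfies the estimates \eqref{outer} with other constants. The associated Ricci flow $g(t)$ comes out of $Z$.
\item Let $(M',g'(t))$ come out of $Z$. Suppose there are times $t_j\to0$ and diffeomorphisms $\Theta_j:M\to M'$, equal to the identity on $\{r\geq2\Lambda\sqrt{t_j}\}$, such that $\|\Theta_j^*g'(t_j)-\bar g(t_j)\|\leq\delta\psi$. Then $g'$ is equivalent to $g$.
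\end{enumerate}
\end{prop}
\begin{proof}
(1) Solve \eqref{rdt} with $h(t_0)=0$. By Lemma \ref{lem-contr}, these solutions converge as $t_0\to0$. The local estimates up to the initial time, applied at scale $r$, show that the limit is smooth on $Z$ up to $t=0$, vanishes at $t=0$, and satisfies $|\nabla^kh|\leq C_ktr^{-2-k}$ for $r\gg\sqrt t$.

Let $\Xi_t$ be the flow of $-W$ from a fixed positive time. Then $g(t)=\Xi_t^*\hat g(t)$ is a Ricci flow. Since $W$ is smooth on $Z$ up to $t=0$, there is an open embedding $\iota:Z\to M$ with $\Xi_t\circ\iota\to\Id$ as $t\to0$. Since $|W|\leq C/\sqrt t$, trajectories travel a distance at most $C\sqrt t$ up to time $t$. So $g(t)$ satisfies Definition \ref{def-out} with respect to $\iota$.

(2) Let $\hat g_j$ solve the Ricci--DeTurck flow with $\hat g_j(t_j)=\Theta_j^*g'(t_j)$. By uniqueness of complete Ricci flows with bounded curvature \cite{CZ}, we have $\hat g_j(t)=\Theta_{j,t}^*g'(t)$. Here $t\mapsto\Theta_{j,t}^{-1}(y)$ is the trajectory of $-W_j$ which starts at $\Theta_j^{-1}(y)$ at time $t_j$.

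By Lemma \ref{lem-contr}, $\hat g_j\to\hat g$ smoothly on compact subsets of $M\times(0,T]$, and $|W_j|\leq C/\sqrt t$. So a subsequence of the $\Theta_{j,t}$ converges to isometries $\Theta_t:(M,\hat g(t))\to(M',g'(t))$. Their inverses move along $-W$ and tend to the identity on $Z$ as $t\to0$. Hence $\Theta_t\circ\Xi_t$ does not depend on $t$, and it is the required equivalence.
\end{proof}

\subsection{Preservation of curvature constraints}

\begin{prop}\label{prop-pic}
In case (I), suppose that $C(\gamma')$ is weakly PIC and that $\gamma'$ is close enough to $\gamma$. Then the flow given by Proposition \ref{prop-pert} is weakly PIC.
\end{prop}
\begin{proof}
Following \cite{BCW}, let $\ell\geq0$ be the smallest function such that $S=\Rm(\hat g)+\ell I$ is weakly PIC. Let $\epsilon'$ be the scale invariant $C^2$ distance between $\hat g$ and $g_0$. It tends to $0$ as $\gamma'\to\gamma$, and $t\ell\leq C\epsilon'$. Since $C(\gamma')$ is weakly PIC, \eqref{outer} also gives $t\ell\leq C\psi^4$.

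At a point where $\ell>0$, choose an orthonormal basis such that $S$ vanishes on $z\wedge w$, where $z=e_1+ie_2$ and $w=e_3+ie_4$. On this plane $Q(S)\geq0$. So \eqref{shift} gives, in the barrier sense,
\[
(\partial_t-\hat\Delta-W\cdot\nabla)\ell\leq(\rho_1+\rho_2+\rho_3+\rho_4)\,\ell+C\ell^2 .
\]

We claim that $\sum_{a\geq5}\rho_a\geq-(\frac{n-4}2+C\epsilon')/t$. For $n=4$ there is nothing to prove. For $n\geq6$, apply Lemma \ref{lem-ric} to $g_0$ and average over pairs of indices $a,b\geq5$. For $n=5$, consider the isotropic planes $(z+\zeta e_5-\frac14\zeta^2\bar z)\wedge w$, with $\zeta\in\mathbb C$. The value of $S$ on them has a minimum at $\zeta=0$. Its Laplacian in $\zeta$ there shows that $S$ is nonnegative on $e_5\wedge w$. The same holds for $e_5\wedge z$. Adding the two gives $\rho_5\geq-4\ell$, and the claim follows.

On the expander, let $\mathcal V=\min\{R+\frac{n-4}2,\,4|\Ric|\}$, so that $\mathcal V\leq C/f$. We have shown that
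\[
(\partial_t-\hat\Delta-W\cdot\nabla)(t\ell)\leq\frac{1+\mathcal V+C\epsilon'}t\,(t\ell).
\]
By \eqref{basic}, for $b$ large the function $\Psi'=f^{-3/2}+be^{-f}$ satisfies $-\Delta_f\Psi'\geq(\frac54+\mathcal V)\Psi'$. Its first two derivatives are bounded by $C\Psi'$, and its self-similar extension is comparable to $\psi^3$. So for $\epsilon'$ small,
\[
(\partial_t-\hat\Delta-W\cdot\nabla)\Psi'\geq\frac{\frac98+\mathcal V+C\epsilon'}t\,\Psi' .
\]
As $t\ell/\Psi'\leq C\psi$, the maximum principle on $[t_0,t]$ gives $t\ell/\Psi'\leq C(t_0/t)^{1/8}$. Letting $t_0\to0$ shows that $\ell=0$.
\end{proof}

\section{Proofs of Theorems \ref{thmB} and \ref{thmC}}\label{sec-proofs}

Let $\mathcal M(\gamma)$ be the set of equivalence classes of weakly PIC flows coming out of $C(\gamma)$. By Proposition \ref{prop-self}, its elements are expanders. For expanders it is enough to check the hypothesis of Proposition \ref{prop-pert}(2) at time $1$: conjugating by the self-similar diffeomorphisms then gives it at every time.

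\subsection{The flat cone}

\begin{lemma}\label{lem-flat}
If $\gamma$ is the unit round metric on $S^{n-1}$, then $\mathcal M(\gamma)$ consists of the static flow on $\RR^n$.
\end{lemma}
\begin{proof}
Let $(M,g)\in\mathcal M(\gamma)$, and let $\Theta\in SO(n)$ be close to the identity. Composing the embedding of the cone with $\Theta$ gives another element of $\mathcal M(\gamma)$. Cutting off $\Theta$ in $\{\Lambda\leq r\leq2\Lambda\}$ shows that this element satisfies the hypothesis of Proposition \ref{prop-pert}(2) for $\bar g=g_0=g$. So $\Theta$ extends to an isometry of $M$. It follows that $SO(n)$ acts isometrically on $M$, with principal orbit $S^{n-1}$.

Thus $g=ds^2+a(s)^2\gamma$ for $s>0$. At $s=0$, either $a=0$ and the orbit is a point, or $a'=0$ and the orbit is $\mathbb{RP}^{n-1}$. The function $m=a^{n-2}(1-a'^2)$ satisfies
\[
m'=\frac{R\,a^{n-1}a'}{n-1}.
\]
The flow is smooth on the cone up to $t=0$ and has flat initial data. So its curvature vanishes to infinite order at $t=0$. By scaling, $\Rm(g)$ decays faster than any power of $r$, and hence $m\to0$ at infinity.

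Let $(s_0,\infty)$ be the maximal interval on which $a'>0$. There $m$ is nondecreasing. Moreover $m(s_0)\geq0$, with equality only if $a(s_0)=0$. Therefore $m\equiv0$ and $s_0=a(0)=0$, so $(M,g)$ is Euclidean space.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
The metric $\gamma$ is strictly PIC1. By the theorems of Hamilton \cite{Ham82} for $n-1=3$ and Brendle \cite{Bre} for $n-1\geq4$, its normalized Ricci flow remains strictly PIC1 and converges smoothly to a round metric. Scale $\gamma$ down, follow a small multiple of this flow, and then scale up to the unit sphere. This gives a path $(\gamma_s)_{s\in[0,1]}$, continuous in $C^\infty$, from $\gamma$ to a unit round metric, along which all cones $C(\gamma_s)$ are weakly PIC.

Let $J_1$ be the set of $s$ for which $\mathcal M(\gamma_s)$ contains an expander on $\RR^n$. Let $J_2$ be the set of $s$ for which $\mathcal M(\gamma_s)$ has at most one element. Both contain $1$, by Lemma \ref{lem-flat}. The set $J_1$ is closed by Proposition \ref{prop-comp} and open by Propositions \ref{prop-pert} and \ref{prop-pic}. So $J_1=[0,1]$, which proves (1).

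To see that $J_2$ is open, let $s_j\to s\in J_2$ and let $g_j,g_j'\in\mathcal M(\gamma_{s_j})$. By Proposition \ref{prop-comp}, along a subsequence both converge to the unique element $g_0$ of $\mathcal M(\gamma_s)$. Let $\bar g_j$ be given by \eqref{gbar} with $\gamma'=\gamma_{s_j}$. At time $1$, the differences of $g_j$ and $g_j'$ with $\bar g_j$ tend to zero on compact sets. By \eqref{outer}, they are uniformly $O(r^{-2})$ together with their derivatives. So for large $j$ they are at most $\delta\psi$, and Proposition \ref{prop-pert}(2) shows that $g_j$ and $g_j'$ are equivalent.

To see that $J_2$ is closed, let $s_j\in J_2$ tend to $s$ and let $g,g'\in\mathcal M(\gamma_s)$. Propositions \ref{prop-pert} and \ref{prop-pic} give $g_j,g_j'\in\mathcal M(\gamma_{s_j})$ which converge to $g$ and $g'$, together with their embeddings of the cone. For each $j$ these two flows are equivalent. By the Arzel\`a--Ascoli theorem, the equivalences subconverge to an equivalence between $g$ and $g'$.

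Hence $J_2=[0,1]$, which proves (2).\qed

\subsection{Proof of Theorem \ref{thmC}}
For each singular point, let $g_0$ be the expander given by Theorem \ref{thmB}, and consider case (II) of Section \ref{sec-pert}. For $T$ small, Proposition \ref{prop-pert}(1) gives a flow $g$ coming out of $Z$. The solution $\hat g$ does not depend on $T$, and $\epsilon\to0$ as $T\to0$. So for each $L$, the scale invariant $C^2$ distance between $\hat g$ and $g_0$ on $\{r\leq L\sqrt t\}$ tends to zero with $t$. On the complement of this set, $t|\Rm|\leq C/L^2$. Thus $g$ satisfies \eqref{almost}.

Now let $g'$ be any flow which comes out of $Z$ and satisfies \eqref{almost}, and let $t_j\to0$. Consider the rescaled flows $t_j^{-1}g'(t_j\,\cdot)$, based in the component of $\{r\leq\Lambda\sqrt{t_j}\}$ that belongs to a given singular point. By Definition \ref{def-out}, \eqref{outer} and Hamilton's compactness theorem, a subsequence converges to a flow coming out of the tangent cone $C(\gamma)$. The limit is weakly PIC by \eqref{almost}. By Theorem \ref{thmB}, it is equivalent to $g_0$.

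Doing this at every singular point, we obtain diffeomorphisms $\Theta_j:M\to M'$, equal to the identity on $\{r\geq2\Lambda\sqrt{t_j}\}$, such that for each $L$,
\[
\|\Theta_j^*g'(t_j)-\bar g(t_j)\|\to0\qquad\text{uniformly on }\{r\leq L\sqrt{t_j}\}.
\]
On the complement, \eqref{outer} bounds this quantity by $Ct_j/r^2\leq C\psi/L$. So the hypothesis of Proposition \ref{prop-pert}(2) holds for large $j$, and $g'$ is equivalent to $g$ for a short time. Uniqueness of the Ricci flow on closed manifolds extends the equivalence to all later times.\qed

\end{document}
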